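# Manin's conjecture for homogeneous spaces of split solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant, for every smooth projective variety over a number field on which a split connected solvable group acts with a dense orbit and connected generic stabilizer. This includes all smooth one-sided equivariant compactifications of unipotent and split solvable groups. The main step is a rigidity theorem for measures on adelic solvmanifolds.

## 1. Introduction

Let $F$ be a number field. A *split solvable group* is an $F$-group $G=T\ltimes U$ with $T\cong\mathbb G_m^r$ and $U$ unipotent. Adelic metrics are continuous and come from an integral model at almost all places.

**Theorem 1.** *Let $X$ be a smooth projective geometrically integral $F$-variety of positive dimension. Suppose that a split solvable group acts on $X$ with a dense orbit $X^\circ$ whose stabilizers are connected. Let $H$ be the height attached to any adelic metric on $-K_X$, and let $b=\operatorname{rank}\operatorname{Pic}X$. Then*
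$$\#\{x\in X^\circ(F):H(x)\le B\}\sim\alpha(X)\tau(X)\,B(\log B)^{b-1}.$$

Here
$$\alpha(X)=\frac1{(b-1)!}\int_{\operatorname{Eff}(X)^\vee}e^{\langle K_X,y\rangle}dy,\qquad \tau(X)=L^*(1,\operatorname{Pic}\bar X)\prod_v\frac{\tau_v(X(F_v))}{L_v(1,\operatorname{Pic}\bar X)},$$
where $\tau_v$ is the local Tamagawa measure and $L_v=1$ for $v\mid\infty$. Since $X$ is $F$-rational, this is Peyre's constant. Since the metric is arbitrary, equidistribution in $X(\mathbb A)$ follows [Pe, Prop. 3.3].

**Corollary.** *The Manin–Peyre formula holds over every number field for smooth projective varieties of the following kinds:*

1. *one-sided equivariant compactifications of a split solvable group;*
2. *equivariant compactifications of a homogeneous space of a unipotent group, including Bott–Samelson varieties and smooth Schubert varieties of split groups;*
3. *spherical varieties of a split reductive group on which a Borel subgroup has connected generic stabilizer, including all bi-equivariant compactifications of split reductive groups.*

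### Previous results

The conjecture is known for flag varieties [FMT], toric varieties [BT], toric bundles over flag varieties [StT], and compactifications of vector groups [CLT]. It is also known for wonderful compactifications of semisimple groups and some related spaces [STT, GMO, GO], and for families of spherical Fano varieties of semisimple rank one [BBDG].

For nonabelian solvable groups, the best general results I know are these.

* Shalika and Tschinkel [ST] treat unipotent groups when **both** the left and right actions extend to $X$, and the boundary has normal crossings with geometrically irreducible components.
* Wang [Wa], completing work of Tanimoto and Tschinkel [TT], treats strictly split one-sided compactifications of the **two-dimensional** group $\mathbb G_a\rtimes\mathbb G_m$ over $\mathbb Q$.

Theorem 1 allows any dimension, any number field, a one-sided action, nontrivial stabilizers and an arbitrary boundary. Unlike several of the cited results, it gives no error term and does not cover nonsplit tori or other line bundles.

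Connectedness cannot be dropped. The group $(\mathbb G_a\rtimes\mathbb G_m)^2$ acts on $\operatorname{Hilb}^2(\mathbb P^1\times\mathbb P^1)$ with generic stabilizer of order two. There $b=3$, but every dense open set has $\gg B(\log B)^3$ points of height at most $B$ [LR].

### Method

We start from the mechanism of Ito's paper [Ito], which follows [CLT, PSTVA]. There, local height integrals are computed on residue discs along the boundary, and each nontrivial character loses mass along a divisor where it has a pole. We use these discs as the steps of a random walk indexed by primes, and show that the walk forces every limit measure to be Haar measure. No summation over the automorphic spectrum is needed.

Several other ideas are borrowed. The unfolding in §3 is that of [DRS, EM, GMO]. Accumulating small gains over many primes goes back to Hooley [Ho]. Induction through central extensions goes back to Furstenberg [Fu]. We also use Gowers norms [Go], Leibman's theorem [Le], and an argument in the style of Mineka [Mi].

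## 2. A rigidity theorem

We write $O_v,\pi_v,q_v$ as usual. We use the standard character $\psi$ of $\mathbb A/F$ and self-dual local measures. "Large $v$" means all but finitely many finite places. All data are spread out to integral models, and $K_v=G(O_v)$ for large $v$.

Let $t:G\to T$ be the projection, and put
$$[G]=G(\mathbb A)/G(F),\qquad \Xi_G=[G]\times\mathbb R,\qquad\widehat G=G(\mathbb A)\times\mathbb R.$$
The group $\widehat G$ acts on $\Xi_G$ on the left. The *level*
$$\Lambda(g,s)=(\log|t(g)|_{\mathbb A},s)\in\mathbb R^{r+1}$$
is defined on both spaces. We normalize the invariant (Haar) measure on $\Xi_G$ so that $\Lambda$ sends it to Lebesgue measure.

The map $\Xi_G\to\Xi_T$ is proper. Call a Radon measure on $\Xi_G$ *admissible* if it projects to Haar measure on $\Xi_T$. For $\varphi\in C_c(\Xi_G)$, let $\|\varphi\|_*$ be the integral over $\Xi_T$ of the fibrewise supremum of $|\varphi|$. Then
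$$\int|\varphi(gz)|\,d\nu(z)\le\|\varphi\|_*\qquad(g\in\widehat G,\ \nu\text{ admissible}).\tag{2.1}$$

**Limit principle.** Suppose $\nu_n=p*\nu_n'$ for a fixed probability measure $p$ on $\widehat G$, and the projections of both sequences to $\Xi_T$ converge vaguely to Haar measure. Along a subsequence they have admissible vague limits $\nu,\nu'$. Fatou's lemma gives $\nu\ge p*\nu'$. Both sides have the same projection, so $\nu=p*\nu'$.

Now let $Y$ be a smooth projective geometrically integral $F$-variety, and let $Y^\circ$ be the complement of finitely many prime divisors $D_\alpha$. Let $\sigma:Y^\circ\to G$ be a dominant morphism, and fix integers $\kappa_\alpha$.

For large $v$, let $P_v$ be the probability measure on $Y(F_v)$ that is uniform modulo every power of $\pi_v$. Let $\mathbf i(y)=(i_\alpha(y))$ be the intersection multiplicities of $y\in Y^\circ(F_v)$ with the $D_\alpha$. Let $p_v$ be the law under $P_v$ of
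$$\hat\sigma(y)=\Big(\sigma(y),\ \sum_\alpha\kappa_\alpha i_\alpha(y)\log q_v\Big)\in G(F_v)\times\mathbb R\subset\widehat G.$$

**Theorem 2.** *Let $\mathcal V$ be a cofinite set of such places. For each finite $S\subset\mathcal V$, let $\nu^S$ be an admissible measure on $\Xi_G$. Suppose that*
$$\nu^S=p_v*\nu^{S\cup\{v\}}\qquad(v\in\mathcal V\setminus S).$$
*Then every $\nu^S$ is Haar measure.*

We record some local facts. Let $E_\alpha$ be the field of constants of $D_\alpha$, and let $r_\alpha(v)$ count its primes of degree one over $v$. Define a cocharacter $\mu_\alpha$ of $T$ by
$$\langle\lambda,\mu_\alpha\rangle=\operatorname{ord}_{D_\alpha}(\lambda\circ t\circ\sigma),$$
and put $e_\alpha=(-\mu_\alpha,\kappa_\alpha)\in\mathbb R^{r+1}$. For large $v$,
$$t(\sigma(y))\in T(O_v)\prod_\alpha\mu_\alpha(\pi_v)^{i_\alpha(y)},\qquad\Lambda(\hat\sigma(y))=\log q_v\sum_\alpha i_\alpha(y)e_\alpha.$$
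Moreover, for some fixed $N$,
$$P_v(\mathbf i=\mathbf 1_\alpha)=\frac{r_\alpha(v)+O(q_v^{-1/2})}{q_v},\qquad P_v(|\mathbf i|\ge j)\ll\min(q_v^{-2},q_v^{-j/N})\quad(j\ge2).\tag{2.2}$$
The first formula and the bound $q_v^{-2}$ follow from Lang–Weil and Hensel's lemma. The last bound follows by pulling back to a log resolution. The same resolution shows that local Weil functions of the boundary have a finite exponential moment at every place.

## 3. Theorem 2 implies Theorem 1

### 3.1. Geometry

The orbit $X^\circ$ has an $F$-point [Bo, 15.11]. Let $I$ be its stabilizer. The image of $I$ in $T$ is a subtorus. Replacing $G$ by the preimage of a complementary subtorus, we may assume $I\subset U$.

A Malcev basis through $I$ gives $X^\circ=G/I\cong\mathbb G_m^r\times\mathbf A^k$ and a section $\sigma_0:X^\circ\to G$. Hence $G(F)$ and $G(\mathbb A)$ act transitively on $X^\circ(F)$ and $X^\circ(\mathbb A)$. Also $X$ is rational, so $\operatorname{Pic}\bar X$ is torsion-free and $H^1(F,\operatorname{Pic}\bar X)=0$.

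The boundary is a divisor $\bigcup_{\alpha\in\mathcal A}D_\alpha$. Let $\bar{\mathcal A}$ index its geometric components, and let $M=X^*(T)$. There is an exact sequence
$$0\to M\to\mathbb Z^{\bar{\mathcal A}}\to\operatorname{Pic}\bar X\to0,\tag{3.1}$$
and likewise over $F$. Thus $b=|\mathcal A|-r$, and the cocharacters $\mu_\alpha$ attached to $t:X^\circ\to T$ generate $X_*(T)$. By linearization and the Lie–Kolchin theorem, the $D_\alpha$ generate $\operatorname{Eff}(X)$.

Let $\omega$ be a nonzero invariant top form on $X^\circ$, and write $\operatorname{div}(\omega^{-1})=\sum\kappa_\alpha D_\alpha$. Vector fields from $\operatorname{Lie}G$ are tangent to the boundary, so a nonzero top wedge of them vanishes along every $D_\alpha$. Therefore $-K_X\sim\sum\rho_\alpha D_\alpha$ with all $\rho_\alpha\ge1$. It follows that $H$ has the Northcott property on $X^\circ(F)$, and that some linear form is positive on all the $e_\alpha$.

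Put $H_v=\|\omega^{-1}\|_v^{-1}$. Then $H=\prod H_v$ extends to $X^\circ(\mathbb A)$, and $\tau_v=|\omega|_v/H_v$. Let $dx$ be the quotient measure on $X^\circ(\mathbb A)$, with $[I]$ of volume one. Tate's formula for the volume of $\mathbb A^1/F^\times$ gives
$$m:=H^{-1}dx=\zeta_F^*(1)^{-r}\prod_vm_v,$$
where $m_v=(1-q_v^{-1})^{-r}\tau_v$ at finite places and $m_v=\tau_v$ at infinite places.

### 3.2. Equidistribution on the torus

Put $c_X=\alpha(X)\tau(X)$.

**Proposition 3.** *The image of $m/(c_X(\log B)^{b-1})$ under $x\mapsto(t(x),\log(H(x)/B))$ converges vaguely to Haar measure on $\Xi_T$. This remains true if finitely many places are omitted from $t(x)$ and $H(x)$.*

*Proof.* Split $\Xi_T=[T]^1\times\mathbb R^{r+1}$ using the diagonal positive reals at infinity. It suffices to test against $\chi\otimes f$, with $\chi$ a character of $[T]^1$ and $f\in C_c(\mathbb R^{r+1})$.

Let $m_v^\chi$ be the image of $\chi(t(x_v))m_v$ under $x_v\mapsto\Lambda(t(x_v),\log H_v(x_v))$. Put $\chi_\alpha=\chi\circ\mu_\alpha\circ N_{E_\alpha/F}$. Use the convolution norm $\|\gamma\|=\int e^{\delta|s|}d|\gamma|(s)$, with $\delta>0$ small. By (2.2), for large $v$,
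$$m_v^\chi=\delta_0+\sum_\alpha\sum_{\substack{\mathfrak p\mid v\\ \deg\mathfrak p=1}}\frac{\chi_\alpha(\mathfrak p)}{q_v}\,\delta_{e_\alpha\log q_v}+O(q_v^{-5/4}).$$
Comparing Euler factors gives
$$\mathop{*}_vm_v^\chi=\gamma*\mathop{*}_\alpha\Big(\sum_{\mathfrak a\subset O_{E_\alpha}}\frac{\chi_\alpha(\mathfrak a)}{N\mathfrak a}\,\delta_{e_\alpha\log N\mathfrak a}\Big),\qquad\|\gamma\|<\infty.\tag{3.2}$$

By Hecke's theorem, $\sum_{N\mathfrak a\le u}\chi_\alpha(\mathfrak a)=c_\alpha u+o(u)$. Here $c_\alpha=\zeta^*_{E_\alpha}(1)$ if $\chi_\alpha=1$, and $c_\alpha=0$ otherwise. So the convolution over $\alpha$ in (3.2) is the image under $(u_\alpha)\mapsto\sum u_\alpha e_\alpha$ of a measure on $\mathbb R_{\ge0}^{\mathcal A}$ with two properties. It has bounded variation on unit cubes. As all coordinates tend to infinity, it approaches $\prod c_\alpha$ times Lebesgue measure weakly.

The fibre over $(0,1)$ is a compact polytope of dimension $b-1$. It meets the open orthant, as one sees by intersecting the $D_\alpha$ with a complete intersection curve. By (3.1), the image of Lebesgue measure has density $\alpha(X)$ at $(0,1)$.

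Among unit cubes near the fibre over $(0,\log B)$, only $o((\log B)^{b-1})$ lie within a fixed distance of a coordinate hyperplane. Consequently the convolution over $\alpha$, tested against $f(\cdot+s-(0,\log B))$ and divided by $(\log B)^{b-1}$, tends to $\alpha(X)\prod c_\alpha\int f$. It is uniformly $O((1+|s|)^{b-1})$. By dominated convergence, the required limit, before division by $c_X$, is
$$\zeta_F^*(1)^{-r}\,\gamma(\mathbb R^{r+1})\,\alpha(X)\prod_\alpha c_\alpha\int f.$$
For $\chi=1$ this is $c_X\int f$, since $L(s,\operatorname{Pic}\bar X)=\zeta_F(s)^{-r}\prod\zeta_{E_\alpha}(s)$.

Suppose all $\chi_\alpha$ are trivial. Since the $\mu_\alpha$ generate $X_*(T)$, the character $\chi$ has finite order. By class field theory it defines an element of the kernel of
$$H^2(F,M)\to H^2(F,\mathbb Z^{\bar{\mathcal A}})=\bigoplus_\alpha H^1(E_\alpha,\mathbb Q/\mathbb Z).$$
This kernel vanishes because $H^1(F,\operatorname{Pic}\bar X)=0$. Hence the limit is zero for $\chi\ne1$.

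Omitting a place replaces $m_v^\chi$ by $m_v(X(F_v))\delta_0$, which changes neither conclusion. ∎

### 3.3. Unfolding

Take $Y=X\times\mathbb P^{\dim I}$, $Y^\circ=X^\circ\times I$ and $\sigma(x,u)=\sigma_0(x)u$. Give the new boundary divisor the coefficient $\kappa=0$.

For a finite set $S$ of large places, let $m^S$ be the image of $m$ under forgetting the coordinates in $S$. Define
$$\nu_B^S(\varphi)=\frac1{c_X(\log B)^{b-1}}\int\!\!\int_{[I]}\varphi\Big(\sigma_0(x^S)u,\ \sum_{v\notin S}\log H_v(x_v)-\log B\Big)\,du\,dm^S(x^S).$$
Since $du$ is $I(F_v)$-invariant, $\nu_B^S=p_v*\nu_B^{S\cup\{v\}}$. By Proposition 3, the limit principle and a diagonal argument, every sequence $B\to\infty$ has a subsequence whose limits satisfy the hypotheses of Theorem 2. Hence $\nu_B^\varnothing$ tends to Haar measure.

For $\phi\in C_c([G])$ and $f\in C_c(\mathbb R)$, unfolding gives
$$\frac1{(\log B)^{b-1}}\int_{[G]}\phi(g)\sum_{x\in X^\circ(F)}\frac{f(\log(H(gx)/B))}{H(gx)}\,dg=c_X\,\nu_B^\varnothing(\phi\otimes f)\longrightarrow c_X\int\phi\int f.$$
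The action extends to the projective variety $X$ and preserves $\omega$. So for each $\varepsilon>0$ there is a neighbourhood of $1$ in $G(\mathbb A)$ on which $|\log H(gx)-\log H(x)|\le\varepsilon$, uniformly in $x$.

Take $\phi\ge0$ of integral one supported there, and approximate $e^s1_{(-1,0]}(s)$ from above and below by $f$. Letting $\varepsilon\to0$ gives
$$\#\{x\in X^\circ(F):B/e<H(x)\le B\}\sim(1-e^{-1})c_XB(\log B)^{b-1}.$$
Summing over these ranges proves Theorem 1. ∎

## 4. Proof of Theorem 2: local preparations

We induct on $\dim U$; the case $U=1$ is the hypothesis. It suffices to treat $\nu=\nu^\varnothing$. By induction:

> **(Ind)** For every nontrivial subgroup $U'\subset U$ normal in $G$, every $\nu^S$ projects to Haar measure on $\Xi_{G/U'}$.

### 4.1. Test functions

Let $C$ be the centre of $U$. Take an open set $\mathcal U\subset T(\mathbb A)$ that injects into $[T]$. Take $f_0\in C_c(\mathcal U\times\mathbb R)$ and $\Phi\in C([U])$, both invariant under compact open subgroups of the finite adelic points. Suppose that
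$$\Phi(cu)=\psi(\xi(c))\Phi(u)\qquad(c\in C(\mathbb A))$$
for an $F$-linear form $\xi$ on $C$. Define
$$\varphi(tuG(F),s)=f_0(t,s)\Phi(u)\quad(t\in\mathcal U),$$
and extend by zero. Partitions of unity and Fourier expansion along $[C]$ show that such functions determine Radon measures.

If $\xi$ kills a $T$-stable line $Z\subset C$, then $\varphi$ descends to $\Xi_{G/Z}$ and (Ind) applies. So assume it kills no such line. Then all weight spaces of $C$ are lines, the Haar integral of $\varphi$ is zero, and we must prove
$$\nu(\varphi)=0.\tag{4.1}$$

Identify each weight line with $\mathbb G_a$. Let $\mathcal H_v\subset L^2(\Xi_G)$ consist of the $K_v$-invariant functions whose average over $Z(\pi_v^{-1}O_v)$ vanishes for every weight line $Z\subset C$. This space is closed and stable under translations at other places. It contains $\varphi$ for large $v$.

### 4.2. A spectral gap

Call a polynomial map $u:\mathbf A^1\to U$ over $F_v$ *integral* if $\log u$ has integral coefficients.

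**Lemma 4.** *For each $d_0$ there is $c>0$ such that the following holds for large $v$. If $u$ is nonintegral, $u(0)=1$ and $\deg\log u\le d_0$, then*
$$\|\mathbb E_{s\in O_v}f(u(s)\,\cdot)\|_2\le(1-c)\|f\|_2\qquad(f\in\mathcal H_v).$$

*Proof.* Let $\|f\|_2=1$, and suppose the left side is at least $1-\varepsilon$. The function $\ell(g)=\|f(g\,\cdot)-f\|_2$ is symmetric, subadditive and zero on $K_v$. We have
$$\mathbb E_{s,s'}\,\ell(u(s)u(s')^{-1})^2\le4\varepsilon.$$
Replace $u(s)$ by $u(s+s_0)u(s_0)^{-1}$ for a suitable $s_0\in O_v$. This is still nonintegral and equals $1$ at $0$, and now
$$\delta(u):=\mathbb E_s\ell(u(s))\le2\sqrt\varepsilon.$$

Let $(C_i)$ be the upper central series, and take $i$ minimal such that $u$ is integral modulo $C_i$. Multiplying by an integral polynomial map, we may assume $u$ takes values in $C_i$. If $i\ge2$, the bracket gives an injection
$$C_i/C_{i-1}\to\operatorname{Hom}(\operatorname{Lie}U,\ C_{i-1}/C_{i-2}),$$
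which is split over $O_v$ for large $v$. So for some vector $V$ in a fixed basis of $\operatorname{Lie}U$, the commutator $[\exp V,u]$ is nonintegral modulo $C_{i-2}$. It takes values in $C_{i-1}$, and $\delta$ has at most doubled. Iterating, we reach a nonintegral map into $C$.

Fix $t_0\in T(\mathbb Q)$ separating the weights of $C$. The projection to any weight line is a nonzero rational multiple of an integer polynomial in $\operatorname{Ad}t_0$. We thus obtain a nonintegral polynomial $P$ with values in one weight line, of bounded degree, with $P(0)=0$ and $\delta(P)\ll\sqrt\varepsilon$.

Discard its integral terms, and let $as^e$ be the leading term. Take $e-1$ finite differences, and then subtract the values at two independent points. This gives $\mathbb E_s\ell(as)\ll\sqrt\varepsilon$, since $e!$ is a unit. But $a\notin O_v$, so the average of $f$ over $aO_v$ vanishes. Hence $\mathbb E_s\ell(as)\ge1$, and $\varepsilon\gg1$. ∎

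### 4.3. A boundary divisor

Fix a weight line $Z\subset C$, with weight $\lambda$. Choose a boundary divisor $D$ as follows.

* If $\lambda\ne0$, let $D$ be a zero of $\lambda\circ t\circ\sigma$.
* If $\lambda=0$, let $D$ be a pole of the $U$-valued map $\sigma\cdot t(\sigma)^{-1}$.

Such a divisor exists because $\sigma$ is dominant and $Y$ is projective. Write $E,\mu,\kappa$ for its data, and put $d=[E:F]$ and $m_0=\langle\lambda,\mu\rangle\ge0$.

Choose an affine open set $V$ of the integral model that meets $D$ and no other boundary divisor. We may assume it has étale coordinates, the first of which, $\varpi$, defines $D\cap V=\operatorname{Spec}R$. The completion along $D$ is then $R[[\varpi]]$. Separating polar parts along a central series of $U$ gives a factorization
$$\sigma=k\cdot u_D(\varpi^{-1})\cdot\mu(\varpi),\qquad k\in G(R[[\varpi]]),\quad u_D\in U(R[s]),\quad u_D(0)=1.\tag{4.2}$$
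If $u_D\ne1$, shrink $V$ so that some coefficient of $\log u_D$, in a weight basis, is a unit of $R$.

Points of $V(O_v)$ with $\operatorname{ord}_v\varpi=1$ correspond to pairs $(y_0,\varpi)\in\operatorname{Hom}(R,O_v)\times\pi_vO_v^\times$, with product measure. The point $y_0$ determines a prime $\mathfrak p$ of $E$ of degree one over $v$. Let $\Omega_{\mathfrak p}$ be the set of points belonging to $\mathfrak p$, and put $\Omega_v=\bigsqcup_{\mathfrak p\mid v}\Omega_{\mathfrak p}$. By Lang–Weil,
$$P_v(\Omega_{\mathfrak p})=q_v^{-1}(1+O(q_v^{-1/2})),\qquad P_v(\{\mathbf i=\mathbf 1_D\}\setminus\Omega_v)\ll q_v^{-2}.\tag{4.3}$$
Define
$$B_{\mathfrak p}f(z)=\mathbb E_{y\in\Omega_{\mathfrak p}}\,\mathbb E_{k\in K_v}\,f(\sigma(y)kz).$$

**Lemma 5.** *At least one of the following holds.*

**(I)** *There is $c>0$ such that $\|B_{\mathfrak p}f\|_2\le(1-c)\|f\|_2$ for large $v$, all $\mathfrak p$ of degree one over $v$, and all $f\in\mathcal H_v$.*

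**(II)** *All weights of $\mu$ on $\operatorname{Lie}U$ are nonnegative, $m_0>0$, and $\sigma(\Omega_v)\subset K_v\mu(\pi_v)$ for large $v$.*

*Proof.* Suppose some weight is negative. For $g\in\sigma(\Omega_{\mathfrak p})$, the operator $\operatorname{Ad}g$ on $\operatorname{Lie}U$ has a nonintegral eigenvalue. So $\operatorname{Ad}(g)V_0$ is nonintegral for some integral vector $V_0$. Replace $k$ by $\exp(sV_0)k$ in the definition of $B_{\mathfrak p}$, and apply Lemma 4 to $\exp(s\operatorname{Ad}(g)V_0)$. This gives (I).

Suppose all weights are nonnegative and $u_D\ne1$. Put $\varpi=\pi_v/s$ with $s\in O_v^\times$. By (4.2),
$$\sigma(y)\in K_v\,u(s)\,\mu(\pi_v),\qquad u(s)=\mu(s)\,u_{D,y_0}(s/\pi_v)\,\mu(s)^{-1}.$$
The map $u$ is a nonintegral polynomial of bounded degree with $u(0)=1$. Averaging over $O_v^\times$ instead of $O_v$ costs $O(1/q_v)$, so Lemma 4 again gives (I).

In the remaining case $u_D=1$. Then $\sigma\cdot t(\sigma)^{-1}$ has no pole along $D$. Hence $\lambda\ne0$ and $m_0>0$, which gives (II). ∎

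## 5. Resampling the primes that meet $D$

We next replace the primes at which a random point meets $D$ by the prime factors of a random integer of $E$. That integer can then be shifted additively.

Let $W=w!$, with $w$ so large that all places excluded so far divide $W$. For a parameter $Q$, put
$$S=\{v\nmid W\infty:q_v\le Q\}.$$
We always let $Q\to\infty$ with $w$ fixed.

**A random integer.** Fix a narrow round cone about $1$ in $E\otimes\mathbb R$. By discreteness of the units, it contains no two distinct associated integers. Choose $x\in O_E$ in this cone, coprime to $W$ and with absolute norm $Nx\le Q$, with probability proportional to $1/Nx$. Put $\delta_W=\prod_{\mathfrak p\mid W}(1-N\mathfrak p^{-1})$. Counting lattice points in the cone gives the following as $Q\to\infty$.

* The normalizing sum is $\asymp\delta_W\log Q$, with constants independent of $w$.
* The integer $x$ tends to infinity in probability, and equidistributes modulo each fixed ideal coprime to $W$.
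* For fixed $j\in O_F$, the laws of $x$ and $x_j:=x+Wj$ differ by $o(1)$ in total variation.

Write $n=N_{E/F}x$ and $n_j=N_{E/F}x_j$. We ignore the event $x_j=0$, which has probability $o(1)$.

**The associated translation.** Choose independent points $y_{\mathfrak p}$, distributed as $P_v$ conditioned on $\Omega_{\mathfrak p}$. For nonzero $x$ coprime to $W$, define $h(x)\in\widehat G$ by these components:

* the real component is $\kappa\log Nx$, and the component at $v\mid W\infty$ is $1$;
* at other $v$ with $\operatorname{ord}_vn\ne1$, it is $\mu(n)$;
* if $\operatorname{ord}_vn=1$, it is the element of $T(O_v)\sigma(y_{\mathfrak p})$ above $\mu(n)$, where $\mathfrak p\mid v$ divides $x$.

Put $\varphi_x(z)=\mathbb E\,\varphi(h(x)z)$, averaging over the $y_{\mathfrak p}$. Modulo $U(\mathbb A)$ we have
$$h(x)\equiv\mu(n)\,a(x),\qquad a(x)=\big((\mu(n)^{-1})_{v\mid W\infty},\ \kappa\log Nx\big),\tag{5.1}$$
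where $\mu(n)\in T(F)$ is embedded diagonally. In case (II) this is an equality.

Since $n_j\equiv n\pmod W$, the finite part of $a(x_j)a(x)^{-1}$ lies in any prescribed open subgroup once $w$ is large. Its archimedean and real parts tend to the identity in probability.

**The other primes.** For $v\nmid W\infty$, sample $y$ from $P_v$ conditioned on $y\notin\Omega_v$. Put $g_v'=1$ if $\mathbf i(y)=0$, and $g_v'=\hat\sigma(y)$ otherwise. Make all these choices independently. Let $p'_S$ be the law of $g'_S=\prod_{v\in S}g_v'$, and put
$$\nu'=p_S'*\nu^S.$$
This measure is admissible and satisfies the conclusion of (Ind).

**Proposition 6.** *Given $\varepsilon>0$, for all sufficiently large $w$ and every $j\in O_F$,*
$$\limsup_{Q\to\infty}\big|\nu(\varphi)-\mathbb E_x\,\nu'(\varphi_{x_j})\big|\le\varepsilon.$$

*Proof.* By (2.1) and approximate translation invariance, we may take $j=0$. On the product of the spaces $(Y(F_v),P_v)$, the functions
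$$\mathcal M_{S'}(y)=\int\varphi\Big(\prod_{v\in S'}\hat\sigma(y_v)\,z\Big)d\nu^{S'}(z)$$
form a martingale, bounded by $\|\varphi\|_*$ and with mean $\nu(\varphi)$. Let $\mathcal M$ be its $L^1$ limit.

Let $\mathcal D\le C_0$ be a probability density depending only on coordinates in $S$. It is independent of the coordinates in $S_W=\{v\in\mathcal V:v\mid W\}$. Hence
$$|\mathbb E(\mathcal D\mathcal M_S)-\nu(\varphi)|=|\mathbb E(\mathcal D(\mathcal M-\mathcal M_{S_W}))|\le C_0\|\mathcal M-\mathcal M_{S_W}\|_1.\tag{5.2}$$
The right side tends to zero as $w\to\infty$.

Call $x$ *good* if the ideal $(n)$ is squarefree and $\sum_{\mathfrak p\mid x}N\mathfrak p^{-1/2}\le1$. For $Q$ large in terms of $w$, summing over multiples gives $\Pr(\mathfrak a\mid x)\ll1/N\mathfrak a$, uniformly in $\mathfrak a$ and $w$. So $x$ is good with probability $1-o_{w\to\infty}(1)$.

Sample $x$ conditioned on being good. For $v\in S$, sample $y_v$ from $\Omega_{\mathfrak p}$ if some $\mathfrak p\mid v$ divides $x$, and from the complement of $\Omega_v$ otherwise. The resulting point determines $x$. By (4.3) and Mertens' theorem, the product measure of the set belonging to a given good $x$ is
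$$\gg\frac1{Nx}\prod_{v\in S}(1-P_v(\Omega_v))\gg\frac1{Nx\,\delta_W\log Q}.$$
The sampling density is therefore bounded independently of $w$, and (5.2) applies.

By $K_v$-invariance of $\varphi$, the sampled translation may be replaced by $h(x)\prod_{v\in S,\,v\nmid n}g_v'$. This equals $h(x)g_S'$ unless $g'_v\ne1$ for some $v\mid n$. That event has probability $O(\sum_{v\nmid W\infty}q_v^{-2})$. By (2.1), this event and the bad $x$ contribute $o_{w\to\infty}(1)$. ∎

Fix $\varepsilon$ and a sufficiently large $w$. To prove (4.1), it suffices to show that $|\nu(\varphi)|\le\varepsilon$.

## 6. Case (I)

Fix $J$ and let $j\in\{1,\dots,J\}$. We first describe $\varphi_{x_j}$ on a fibre $\{gc:c\in Z(\mathbb A)\}$ of $\Xi_G\to\Xi_{G/Z}$, suppressing the real coordinate.

Suppose one of these functions is nonzero on the fibre. Then for some $j$ and some $\tau\in T(F)$, the element $a(x_j)t(g)\tau$ lies in the support of $f_0$. By the remarks after (5.1), for large $x$ it lies in $\mathcal U$ for every $j$. Conjugating $c$ by $\mu(n_j)^{-1}\tau$ gives
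$$\varphi_{x_j}(gc)=\psi\big(\lambda(\tau)^{-1}n_j^{m_0}\xi(c)\big)\,\varphi_{x_j}(g).\tag{6.1}$$
The multiplier is a polynomial phase in $j$ of degree at most $dm_0$.

Put $k=dm_0+1$, let $\mathcal C$ denote complex conjugation, and define
$$\mathcal G_x(z)=J^{-k-1}\sum_{j\in\mathbb Z,\ \mathbf h\in\mathbb Z^k}\ \prod_{\eta\in\{0,1\}^k}\mathcal C^{|\eta|}\varphi_{x_{j+\eta\cdot\mathbf h}}(z),$$
where all indices are restricted to $[1,J]$. Repeated Cauchy–Schwarz gives the usual Gowers inequality
$$|\mathbb E_j\varphi_{x_j}(z)|^{2^k}\ll_k\mathcal G_x(z).$$
The phases in (6.1) cancel in each product. Thus $\mathcal G_x$ descends to $\Xi_{G/Z}$, and $\nu'(\mathcal G_x)$ equals its Haar integral by (Ind).

For large $x$, the levels of all the $h(x_j)$ are within distance $1$ of each other. So the $\varphi_{x_j}$ are supported in a common set of $\nu'$-measure $O_\varphi(1)$. Hölder's inequality now gives
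$$|\nu'(\mathbb E_j\varphi_{x_j})|^{2^k}\ll_{\varphi,k}\int_{\Xi_G}\mathcal G_x(z)\,dz.\tag{6.2}$$

Terms with $\eta\cdot\mathbf h=0$ for some $\eta\ne0$ contribute $O(1/J)$. For any other term, let $S(x)$ be the set of $v\nmid W\infty$ such that
$$\operatorname{ord}_vn_j=1,\qquad v\nmid n_{j+\eta\cdot\mathbf h}\quad\text{for all }\eta\ne0.$$
All factors with $\eta\ne0$ are $K_v$-invariant for $v\in S(x)$. In the Haar integral we may therefore average the factor $\varphi_{x_j}$ over these $K_v$.

This applies an operator $B_{\mathfrak p}$ at each $v\in S(x)$. Operators at other places commute with it, preserve $\mathcal H_v$, and are contractions. By (I), the integral of the term is at most
$$(1-c)^{|S(x)|}\,\|\varphi\|_2^2\,\|\varphi\|_\infty^{2^k-2}$$
in absolute value.

The event $v\in S(x)$ depends on $x$ modulo $v^2O_E$. Any finite collection of these events becomes independent as $Q\to\infty$. For large $v$ with a prime of degree one above it, the limiting probability is at least $1/(2q_v)$. These probabilities have divergent sum, so $|S(x)|\to\infty$ in probability.

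Average (6.2) over $x$ and use Proposition 6. This gives $|\nu(\varphi)|\le\varepsilon+O(J^{-1/2^k})$. Letting $J\to\infty$ settles case (I).

## 7. Case (II)

Now $G=L\ltimes U^+$, where $L$ is the centralizer of $\mu$ and $\operatorname{Lie}U^+=\bigoplus_{i\ge1}\mathfrak u_i$ is the sum of the positive weight spaces. Since $m_0>0$, we have $Z\subset U^+$.

### 7.1. Polynomial orbits

Let $\mathcal P$ be the unipotent $F$-group of polynomial maps into $U^+$ with Lie algebra $\bigoplus_i\mathfrak u_i\otimes F[j]_{\le di}$. Put $\widetilde G=L\ltimes\mathcal P$. There are homomorphisms
$$\operatorname{ev}_j,\ \operatorname{lead}:\widetilde G\to G,$$
both the identity on $L$. The first evaluates at $j$. The second takes the coefficient of $j^{di}$ in $\mathfrak u_i$.

Conjugation by $\mu(N_{E/F}(x+Wj))$, with $j$ a variable, defines a homomorphism $\iota_x:G\to\widetilde G$. On $\Xi_G$, the map $\operatorname{ev}_j\circ\iota_x$ is left translation by $\mu(n_j)$, and $\operatorname{lead}\circ\,\iota_x$ is left translation by $\mu(W^d)$.

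The measures $\mathbb E_x\,a(x)_*\nu'$ and $\mathbb E_x\,(\iota_x)_*a(x)_*\nu'$ are admissible. Along a subsequence of $Q$, they have vague limits $\nu''$ on $\Xi_G$ and $\tilde\nu$ on $\Xi_{\widetilde G}$. These satisfy
$$\operatorname{lead}_*\tilde\nu=\mu(W^d)_*\nu''.$$
By the remarks after (5.1), we may replace $a(x_j)$ by $a(x)$ in Proposition 6. Therefore
$$\Big|\nu(\varphi)-\int\varphi\circ\operatorname{ev}_j\,d\tilde\nu\Big|\le\varepsilon\qquad(j\in O_F).\tag{7.1}$$

Write $U^+/[U^+,U^+]=\bigoplus A_i$ according to the weights of $\mu$. Let $\mathcal R_i\subset\Xi_G$ consist of the points $(luG(F),s)$, with $l\in L(\mathbb A)$ and $u\in U^+(\mathbb A)$, such that
$$\theta(u_\infty)\in F\subset F_\infty\quad\text{for some nonzero $F$-linear form $\theta$ on }A_i.$$
This condition is independent of the representative. The set $\mathcal R_i$ is Borel, and is invariant under $L(\mathbb A)$ and $G(\mathbb A_f)\times\mathbb R$.

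**Proposition 7.** *We have $\nu''(\mathcal R_i)=0$ for all $i$.*

Assume this for the moment. We use Leibman's theorem [Le]: a polynomial map from $\mathbb Z^k$ to a connected simply connected nilpotent Lie group is equidistributed modulo a lattice, along growing boxes, if its image in the maximal torus quotient is.

Take $z=(lP\widetilde G(F),s)$ with $\operatorname{lead}(z)\notin\bigcup\mathcal R_i$. The function $u\mapsto\varphi(luG(F),s)$ on $[U^+]$ has mean zero, because $Z\subset U^+$. It is invariant under some compact open subgroup $K'$ of $U^+(\mathbb A_f)$.

By strong approximation for $\mathcal P$, we may choose the representative $P$ so that $P_f(j)\in K'$ for all $j\in O_F$. We are then evaluating a function of mean zero along the polynomial orbit $P_\infty(j)$ in the nilmanifold $K'\backslash[U^+]$.

The characters of its maximal torus quotient have the form $\exp(2\pi\sqrt{-1}\operatorname{Tr}_{F/\mathbb Q}\theta)$, where $\theta=\sum\theta_i$ is $F$-linear. For $\theta\ne0$, take $i$ maximal with $\theta_i\ne0$. The leading term of $\theta(P_\infty(j))$ is $\beta j^{di}$, where
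$$\beta=\theta_i(\operatorname{lead}P_\infty)\in F_\infty\setminus F.$$
The $di$-th powers of integers span $F$ over $\mathbb Q$. Hence $\operatorname{Tr}(\beta j^{di})$, as a polynomial on the lattice $O_F$, has an irrational coefficient.

By the theorems of Weyl and Leibman, the averages of $\varphi(\operatorname{ev}_jz)$ over growing boxes tend to zero. By Proposition 7 this holds for $\tilde\nu$-almost every $z$. Dominated convergence in (7.1) gives $|\nu(\varphi)|\le\varepsilon$, as required.

### 7.2. Proof of Proposition 7

**Step 1: an equivariant map.** Let $A=A_i\ne0$. The group $G$ acts affinely on $A$, with $L$ acting linearly and $U^+$ by translations. A point represented by $g$ lies in $\mathcal R_i$ exactly when
$$\ell(g_\infty^{-1}\cdot0)=0\tag{7.2}$$
for some nonconstant affine function $\ell$ on $A$ defined over $F$.

Choose an $L$-eigenvector $a_0\in A(F)$, with character $\lambda'$. Let $\mathcal R'\subset\mathcal R_i$ be the set where (7.2) has a nonconstant solution whose linear part kills $a_0$. This is the preimage of a Haar-null set for the quotient $L\ltimes(A/Fa_0)$. By (Ind), $\nu''$ projects to Haar measure there. So $\nu''(\mathcal R')=0$.

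Let $\mathcal L$ be the affine space of affine functions whose linear part takes the value $1$ at $a_0$. Let $G$ act on it by
$$(g\ell)(a)=\lambda'(g)\,\ell(g^{-1}a).$$
On $\mathcal R=\mathcal R_i\setminus\mathcal R'$, equation (7.2) has a unique solution $\ell_g\in\mathcal L(F)$. Uniqueness gives $\ell_{g\gamma}=\gamma^{-1}\ell_g$ for $\gamma\in G(F)$. Hence
$$\Theta:\mathcal R\to\mathcal L(\mathbb A_f),\qquad\Theta(gG(F),s)=g_f\,\ell_g,$$
is a well-defined Borel map. Its domain is invariant under $G(\mathbb A_f)\times\mathbb R$, and it is $G(\mathbb A_f)$-equivariant.

**Step 2: the walk destroys integrality.** Let $\Sigma$ be the set of large places $v\nmid W$ that split completely in all the $E_\alpha$. Then $\sum_{v\in\Sigma}q_v^{-1}=\infty$. We claim that, for some $c>0$,
$$\Pr(g_v'\ell\in\mathcal L(O_v))\le1-c/q_v\qquad(v\in\Sigma,\ \ell\in\mathcal L(F_v)).\tag{7.3}$$
For nonintegral $\ell$ this holds because $g'_v=1$ with probability at least $1/2$.

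For integral $\ell$, consider $f(y)=(\sigma(y)\ell)(0)$. It is regular on the model of $Y^\circ$, with poles of order at most a fixed $N$. Its reduction is nonconstant, because translation by $a_0$ changes $\ell(0)$ and $\sigma$ is dominant modulo $v$. So the reduction has a pole, of order $e\ge1$, along some boundary component.

That component is geometrically irreducible, since $v\in\Sigma$. The zero divisor of the reduction of $f$ has bounded degree. By Lang–Weil, the component has $\gg q_v^{\dim Y-1}$ rational points that are smooth on the boundary and avoid this zero divisor.

On the residue disc of such a point, take a local equation $\varpi$ of the boundary as first coordinate, and fix the other coordinates. Then
$$f=\varpi^{-N}\sum_{k\ge0}b_k\varpi^k,\qquad b_k\in O_v,\quad b_{N-e}\in O_v^\times.$$
Put $\varpi=\pi_vs$. The series in $s$ has Gauss norm at least $q_v^{-(N-e)}$, and its normalized reduction is a nonzero polynomial of degree at most $N$. Hence $|f|_v\ge q_v$ for $s$ outside at most $N+1$ residue classes.

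So $\sigma(y)\ell$ is nonintegral on a set of measure $\gg1/q_v$. This set misses $\Omega_v$. Indeed, $\mu(\pi_v)$ fixes the linear part of $\ell$ and multiplies its constant term by $\pi_v^i$, so $K_v\mu(\pi_v)$ preserves $\mathcal L(O_v)$. This proves (7.3).

**Step 3: the level is insensitive to finitely many steps.** Fix a box $\mathcal B\subset\mathbb R^{r+1}$ and a finite set $S_0\subset\Sigma$. For a finite set $S_1\supset S_0$ of places not dividing $W\infty$, put
$$\Psi(s)=\Pr\big(s+\Lambda(g'_{S_1\setminus S_0})\in\mathcal B\big).$$
Then $\int\Psi=\operatorname{vol}\mathcal B$. Let $\mathcal W$ be the span of the $e_\alpha$ with $D_\alpha\ne D$. We claim that, as $S_1$ exhausts these places,
$$\|\Psi(\cdot+a)-\Psi\|_1\to0\qquad(a\in\mathcal W).\tag{7.4}$$

It suffices to take $a\in\mathbb Re_\alpha$. Group the places into blocks $e^k<q_v\le e^{k+1}$. Call a block *successful* if exactly one of its sampled points meets the boundary, and that point has $\mathbf i=\mathbf 1_\alpha$.

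By (2.2) and the prime ideal theorem, the $k$-th block is successful with probability $\asymp1/k$. Given success, its level is $(k+u)e_\alpha$, where the law of $u$ tends to the uniform law on $[0,1]$.

Fix $N_0$, and then a large $k_0$. The blocks are independent, so for large $S_1$ at least $N_0$ blocks beyond $k_0$ are successful with probability tending to one. Condition on which blocks are successful. After convolution with $1_{\mathcal B}$, the laws of $N_0$ of them may be replaced by uniform laws, with $L^1$ error tending to zero as $k_0\to\infty$.

The $N_0$-fold convolution of the uniform law becomes invariant in total variation under any fixed translation as $N_0\to\infty$. Further convolutions do not increase $L^1$ norms. This proves (7.4).

**Step 4: conclusion.** The set $\mathcal R$ is a countable union of sets
$$\mathcal E=\{z\in\mathcal R:\ \Lambda(z)\in\mathcal B,\ \ \Theta(z)_v\in\mathcal L(O_v)\text{ whenever }q_v>q_0\}.$$
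Choose $S_0\subset\Sigma$ with $q_v>q_0$ for all $v\in S_0$.

The element $a(x)$ commutes with all the $g'_v$ and is independent of them. So the limit principle gives $\nu''=p'_{S_1}*\nu_1$ for some admissible $\nu_1$. By equivariance of $\Theta$,
$$\nu''(\mathcal E)\le\int_{\mathcal R}\mathbb E\Big[\prod_{v\in S_0}1_{\{g_v'\Theta(z)_v\in\mathcal L(O_v)\}}\ \Psi\big(\Lambda(z)+\Lambda(g'_{S_0})\big)\Big]d\nu_1(z).$$
The map $\Lambda$ sends $\nu_1$ to Lebesgue measure. Using (7.3), we obtain
$$\nu''(\mathcal E)\le\operatorname{vol}(\mathcal B)\prod_{v\in S_0}(1-c/q_v)+\mathbb E\,\big\|\Psi(\cdot+\Lambda(g'_{S_0}))-\Psi\big\|_1.$$

By (2.2) and (4.3), $\Lambda(g'_{S_0})\in\mathcal W$ except with probability $O(\sum_{v\in S_0}q_v^{-2})$. Let $S_1$ grow and apply (7.4). This gives
$$\nu''(\mathcal E)\ll_{\mathcal B}\prod_{v\in S_0}(1-c/q_v)+\sum_{v\in S_0}q_v^{-2}.$$
Since $\sum_{v\in\Sigma}q_v^{-1}$ diverges, a suitable $S_0$ makes both terms arbitrarily small. Hence $\nu''(\mathcal E)=0$.

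This proves Proposition 7, and with it Theorems 2 and 1. ∎
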